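\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathsf A}
\newcommand{\sS}{\mathsf S}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\pagestyle{plain}
\title{Supports and characters of irreducible representations of
rational Cherednik algebras of complex reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

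\section{Introduction}

This paper gives a formula for the support, and indeed for the character,
of every irreducible module $L_c(\lambda)$ in category $\cO$ of the
rational Cherednik algebra of a complex reflection group $W$, for every
parameter $c$. The formula is a finite recursion of Kazhdan--Lusztig type.
It is the same for all $W$, and it uses only the characters of $W$ and the
eigenvalues of the Euler element. For trivial $\lambda$, the support was
found by Etingof \cite{E} for Coxeter groups, and by Griffeth and Juteau
\cite{GJ} for all $W$.

The proof rests on an elementary Hodge theory for standard modules, and on
a bound for the center of category $\cO$, which we obtain from the
asymptotics of the Dunkl connection. The classification of reflection
groups is not used.

Section 2 fixes notation. The main theorem is stated and proved for real
parameters in Section 3, and extended to complex parameters in Section 4.
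Section 5, which is independent of Sections 3 and 4, contains the bound for
the center.

\section{Preliminaries}

\subsection{Complex reflection groups}

Let $W$ be a finite group generated by unitary reflections of a space $\h$
of dimension $n$, and let $S$ be its set of reflections. For $s\in S$, let
$\alpha_s\in\h^*$, $\alpha_s^\vee\in\h$ be eigenvectors with eigenvalues
$\varepsilon_s\ne1$, $\varepsilon_s^{-1}$, such that
$\alpha_s(\alpha_s^\vee)=2$. Let $W_a$ be the stabilizer of $a\in\h$, and
let $x_j\in\h^*$, $y_j\in\h$ be dual orthonormal bases.

Define matrices indexed by $\Irr W$ by
$$
\Sigma(z)_{\lambda\mu}=\sum_{d\ge0}[S^d\h^*\otimes\lambda:\mu]z^d,
\qquad \Omega=\Sigma(uz)\Sigma(z)^{-1}.
$$
In terms of characters,
$$
\Omega_{\lambda\mu}=\frac1{|W|}\sum_{w\in W}
\chi_\lambda(w)\overline{\chi_\mu(w)}\,
\frac{\det_{\h^*}(1-zw)}{\det_{\h^*}(1-uzw)}.
$$

\subsection{Cherednik algebras}

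We refer to \cite{EM,GGOR} for the following facts. For a class function
$c$ on $S$, the algebra $H_{t,c}$ is the quotient of
$\C W\ltimes T(\h^*\oplus\h)$ by the relations
$$
[x,x']=[y,y']=0,\qquad
[y,x]=t\,x(y)-\sum_{s\in S}c_s\alpha_s(y)x(\alpha_s^\vee)s,
$$
where $x,x'\in\h^*$ and $y,y'\in\h$. Put $H=H_{1,c}$, and let $\cO_c$ be its
category $\cO$. The standard module $\Delta_c(\lambda)=S\h^*\otimes\lambda$
has a unique irreducible quotient $L_c(\lambda)$. The central element
$$
\kappa=\sum_{s\in S}\frac{2c_s}{1-\varepsilon_s}\,s\in\C W
$$
acts on $\lambda$ by a scalar $\kappa_\lambda$, and the Euler element
$\mathbf h=\sum x_jy_j-\kappa$ satisfies $[\mathbf h,x]=tx$,
$[\mathbf h,y]=-ty$.

We call $c$ {\it real} if $c_{s^{-1}}=\overline{c_s}$ for all $s$. Then the
$\kappa_\lambda$ are real, and each standard module has a $W$-invariant
Hermitian form $\beta$, positive on $\lambda$, for which $y_j$ is adjoint
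to $x_j$. In degree $d$ it is a polynomial in $t$ with leading term
$t^d\beta_0$, where $\beta_0$ is positive definite.

\section{The main theorem -- the case of real parameters}

\subsection{Statement of the theorem}

Let $c$ be real. A term $z^k$, $k\ge1$, in the $(\lambda,\mu)$ entry of a
matrix is said to have {\it slope} $(\kappa_\lambda-\kappa_\mu)/k$. Let
$\mathcal G_r$ be the group of matrices over $\Z[u^{\pm1}][[z]]$ which are
$1$ modulo $z$ and whose other terms all have slope $r$. Induction on the
degree in $z$ gives a unique factorization
\begin{equation}\label{fact}
\Omega=\prod_{r\in\mathbb R}B_r,\qquad B_r\in\mathcal G_r,
\end{equation}
with $r$ increasing from left to right. Put $B=B_1|_{z=1}$. Only finitely
many terms of $\Omega$ are needed to find $B$.

Write $[\sum a_ku^k]_-=\sum\max(-a_k,0)u^k$. Define a matrix $P(u)$ by
$P_{\lambda\lambda}=1$,
\begin{equation}\label{rec}
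P_{\lambda\mu}=\Big[\sum_{\nu\ne\lambda}B_{\lambda\nu}P_{\nu\mu}\Big]_-
\quad\text{if }\kappa_\lambda-\kappa_\mu\in\Z_{>0},
\end{equation}
and $P_{\lambda\mu}=0$ otherwise. This is a recursion on
$\kappa_\lambda-\kappa_\mu$.

\begin{theorem}\label{main}
For all $\lambda,\mu\in\Irr W$ one has
$[\Delta_c(\lambda):L_c(\mu)]=P_{\lambda\mu}(1)$.
\end{theorem}

\begin{corollary}\label{supp}
Let $\Phi_\lambda=\sum_\mu(P(1)^{-1})_{\lambda\mu}\chi_\mu$. A point
$a\in\h$ lies in the support of $L_c(\lambda)$ if and only if
$\Phi_\lambda|_{W_a}\ne0$. In particular, $L_c(\lambda)$ is finite
dimensional if and only if $\Phi_\lambda$ vanishes on all $w$ having the
eigenvalue $1$ in $\h$.
\end{corollary}

\begin{proof}
The restriction functor ${\rm Res}_a$ of \cite{BE} is exact, kills exactly
the modules whose support misses $a$, and sends the class of
$\Delta_c(\mu)$ to that of $\Delta_c(\mu|_{W_a})$
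\cite[Proposition 3.14]{BE}. A module is zero if and only if its class is.
\end{proof}

\begin{example}
Let $W=B_2$ and $c=1/2$. Then $\kappa$ is $2$ on the trivial representation
$\mathbf 1$, $-2$ on ${\rm sgn}$, and $0$ on $\h$ and on the other linear
characters $\epsilon_1,\epsilon_2$. The nonzero off-diagonal entries of $B$
are
$$
B_{\mathbf 1,\epsilon_j}=u(u-1),\qquad B_{\epsilon_j,{\rm sgn}}=u-1,\qquad
B_{\mathbf 1,{\rm sgn}}=u(u-1)^2.
$$
So $P_{\mathbf 1,\epsilon_j}=u$, $P_{\epsilon_j,{\rm sgn}}=1$ and
$P_{\mathbf 1,{\rm sgn}}=[u^3-u]_-=u$. Hence
$\Phi_{\mathbf 1}=\mathbf 1-\epsilon_1-\epsilon_2+{\rm sgn}$, and
$L_c(\mathbf 1)$ has dimension $4$, in agreement with \cite{Chm}.
\end{example}

For trivial $\lambda$, the criteria of \cite{E,GJ}, which extend \cite{VV},
are closed formulas and are quicker to apply than ours. For the groups
$G(\ell,1,n)$, all characters were obtained by categorification
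\cite{RSVV,L3,We}, and all supports in \cite{Wi,SV,L2}. Other groups have
been studied case by case, see \cite{Chm,BP,N}; for exceptional Coxeter
groups, the number of irreducible modules with each support is computed in
\cite{LS}. We know of no earlier formula that covers all $W$ and $\lambda$.

\begin{remark}
The factorization (\ref{fact}) is modeled on the factorization of
$R$-matrices into wall $R$-matrices \cite{OS}. For $S_n$, Gorsky and
Negu\c t \cite{GN} conjectured that wall-crossing for stable bases is given
by the Leclerc--Thibon involution, and Theorem \ref{main} is in the same
spirit. Following signatures and Hodge filtrations through reducibility
points is the method of \cite{ALTV,DV} for real groups; for signatures of
Cherednik modules see \cite{Sh}. We also use finite dimensional versions of
Simpson's ideas on harmonic metrics and on weights as degrees \cite{Si}.
\end{remark}

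\subsection{Proof of Theorem \ref{main}}

We let $t$ decrease from $+\infty$ to $-\infty$, and follow a filtration on
the standard modules. Its character changes from $\Sigma(z)$ to
$\Sigma(uz)$, and the jump at $t=r$ turns out to be $B_r$.

\subsubsection{Truncated modules}

Fix an integer $N>\max|\kappa_\lambda-\kappa_\mu|$, and let $t$ be a
variable, fixed by complex conjugation. A {\it truncated module} is a
$\C[t]$-module $M=M_0\oplus\dots\oplus M_N$ with operators $w,x,y$ which
change the index (the {\it level}) by $0,1,-1$ and satisfy the relations of
$H_{t,c}$, except that the formula for $[y,x]$ is not imposed on $M_N$.
These are the modules over a $\C[t]$-algebra $\mathbf A$. Let
$e_k\in\mathbf A$ be the projector to level $k$, and let $\sS$ be the
semisimple $\C$-algebra spanned by the $we_k$.

For $i=(\lambda,k)$, $0\le k\le N$, let $\Delta_i$ be the truncated standard
module over $\C[t]$ with $\lambda$ placed in level $k$. Over $\C(t)$ these
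modules are absolutely simple and pairwise non-isomorphic. The algebra
$\mathbf A$ is spanned by the monomials $x^Iwe_ky^J$ with
$|I|,|J|\le N-k$. Counting dimensions, we see that they form a basis, and
that $\mathbf A\otimes\C(t)=\prod_i\End(\Delta_i\otimes\C(t))$.

At $t=r$, the simple modules are the quotients $L_i$ of the $\Delta_i$ by
the kernel of $\beta$. They have no self-extensions. Indeed, such an
extension is a quotient of two copies of $\Delta_i|_{t=r}$, and the kernel
of $\beta$ has no composition factor $L_i$.

The element $\mathbf C=\mathbf h-t\sum ke_k$ is central and acts on
$\Delta_{(\lambda,k)}$ by $-\kappa_\lambda-tk$. So $\beta$ can degenerate
only at the real numbers $(\kappa_\lambda-\kappa_\mu)/k$, $1\le k\le N$,
which we call {\it walls}. If $t$ and $\mathbf C$ act on a module by real
scalars $r$ and $\zeta$, then on this module
\begin{equation}\label{theta}
\sum_j[y_j,x_j]=\theta:=(1-e_N)\Big(nr-2\sum_sc_ss\Big)-e_N(\zeta+Nr+\kappa).
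\end{equation}
Here $\theta$ is a self-adjoint central element of $\sS$.

\subsubsection{The Hodge filtration}

Let $\Delta=\Delta_i$, and let $\Delta^\vee\supset\Delta$ be the dual
lattice for $\beta$ in $\Delta\otimes\C(t)$. For real $r$ not a wall, let
$E^r$ consist of the elements of $\Delta^\vee$ all of whose poles (relative
to $\Delta$) are greater than $r$. This is an $\mathbf A$-module, and it
changes only at walls. Set
$$
F^pE^r=\{v\in E^r: v=O(t^{-p})\text{ as }t\to\infty\}.
$$
Then $xF^p\subset F^p$, $yF^p\subset F^{p-1}$ and $tF^p\subset F^{p-1}$. By
the Birkhoff--Grothendieck theorem, $E^r$ has a {\it reduced basis}: a
$\C[t]$-basis $\{b\}$ with integers $p_b$, such that the $t^mb$ with
$0\le m\le p_b-p$ form a $\C$-basis of $F^pE^r$.

Every fiber of $E^r$ inherits a filtration $F$. Its associated graded space
is
$$
G^r=\bigoplus_pF^pE^r/(F^{p+1}E^r+tF^{p+1}E^r).
$$
This space, with its action of $\sS,\gr x,\gr y$, is the same for all
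fibers.

Let $X^r_{\lambda\mu}\in\Z[u^{\pm1}][z]/(z^{N+1})$ count the copies of $\mu$
in $G^r$ for $i=(\lambda,0)$, with $u$ recording $p$ and $z$ the level. The
construction is done level by level, so $i=(\lambda,k)$ gives
$z^kX^r_{\lambda\mu}$. For $r\gg0$ we have $E^r=\Delta$, and for $r\ll0$ we
have $E^r=\Delta^\vee$. By the form of the leading term of $\beta$,
\begin{equation}\label{ends}
X^r=\Sigma(z)\quad(r\gg0),\qquad X^r=\Sigma(uz)\quad(r\ll0).
\end{equation}

We say that the {\it Hodge--Riemann relations} (HR) hold at $r$ if, for all
$i$ and $p$, the form $\beta$ on the fiber $E^r|_{t=r}$ is nondegenerate on
$F^p$, and $(-1)^p\beta$ is positive definite on $F^p\cap(F^{p+1})^\perp$.

\begin{proposition}\label{HR}
HR holds at all but finitely many real $r$.
\end{proposition}

HR holds for $r\gg0$, and between two walls it is a condition on the signs
of finitely many rational functions. So it suffices to show that if HR
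holds just to the right of a real number $r$, then it holds just to the
left. This is done in \ref{ss-pol}--\ref{ss-cross}.

\subsubsection{Polarized modules}\label{ss-pol}

Consider a finite dimensional module $M$ on which $t$ and $\mathbf C$ act by
real scalars. We call $M$ {\it polarized} if it has a positive definite
Hermitian product and an orthogonal decomposition $M=\bigoplus M^p$ into
$\sS$-submodules, such that $W$ is unitary, the levels are orthogonal, and
$$
x_j=\phi_j+\psi_j,\qquad y_j=\phi_j^*-\psi_j^*,
$$
with $\phi_j$ of degree $0$ and $\psi_j$ of degree $1$ in $p$. Put
$F^pM=\bigoplus_{p'\ge p}M^{p'}$ and $\bar F^qM=\bigoplus_{p\le-q}M^p$.
Under HR the fiber $E^r|_{t=r}$ is polarized, by the spaces
$F^p\cap(F^{p+1})^\perp$ and the forms $(-1)^p\beta$.

A finite dimensional $\sS$-module with $2n$ operators is
{\it $\theta$-semistable} if the trace of $\theta$ is $0$ on it and $\le0$
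on all its subobjects. Such objects form an abelian category closed under
extensions, and its simple objects are called {\it stable} \cite{K}.

\begin{lemma}\label{pol}
Let $M$ be polarized.

(i) $M$ is a direct sum of polarized simple modules.

(ii) The given product minimizes the sum $\sum(\|x_j\|^2+\|y_j\|^2)$ of
squared Hilbert--Schmidt norms among all Hermitian products on $M$.

(iii) $\gr_FM$ is $\theta$-semistable and $\gr_{\bar F}M$ is
$(-\theta)$-semistable. Both are stable if $M$ is simple.
\end{lemma}

\begin{proof}
The homogeneous components of (\ref{theta}) are
\begin{equation}\label{mom}
\sum([\phi_j^*,\phi_j]+[\psi_j,\psi_j^*])=\theta,\qquad
\sum[\phi_j^*,\psi_j]=0.
\end{equation}
The second identity gives $\sum([x_j^*,x_j]+[y_j^*,y_j])=0$. This implies
(ii) by the Kempf--Ness theorem \cite{KN}.

If $\pi$ is the orthogonal projector to a subspace stable under an operator
$f$, then
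\begin{equation}\label{proj}
\Tr\pi[f^*,f]=-\|\pi f(1-\pi)\|^2.
\end{equation}
So the orthogonal complement of a submodule is a submodule. Thus $M$ is
semisimple, and its submodules are stable under
$\phi_j,\psi_j,\phi_j^*,\psi_j^*$. Applying this to graphs in $M\oplus M$,
we see that $\End_{\mathbf A}M$ is graded and closed under $*$. Split $M$ by
minimal self-adjoint idempotents of degree $0$. On each summand, an
endomorphism $f$ of nonzero degree is nilpotent and $f^*f$ is a scalar, so
$f=0$. This proves (i).

The operators on $\gr_FM$ are $\phi_j,-\psi_j^*$. By (\ref{mom}) and
(\ref{proj}), the trace of $\theta$ on a subobject is $\le0$. If it is zero,
the subobject is also stable under the adjoint operators, so it is a
submodule of $M$. The case of $\bar F$ is the same.
\end{proof}

\subsubsection{The limit from the right}\label{ss-lim}

Fix $r$, and assume HR just to the right of $r$. Put $\tau=t-r$,
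$R=\C[[\tau]]$, $K=\C((\tau))$ and $R'=\C[[\tau^{1/2}]]$. Fix an eigenvalue
$\zeta$ of $\mathbf C$ at $t=r$. Let $\A$ be the corresponding direct factor
of $\mathbf A\otimes R$, and $\m$ its Jacobson radical. We consider the
indices $i=(\lambda,k)$ with $-\kappa_\lambda-rk=\zeta$.

From now on $\Delta_i,\Delta_i^\vee$ denote the completed lattices in
$V_i=\Delta_i\otimes K$. Thus $\A$ is a lattice in $\A_K=\prod\End V_i$. For
a lattice $T$ we write $\bar T=T/\tau T$. Let $E^\pm=E^{r\pm\epsilon}$ for
small $\epsilon>0$. The completions of $E^+$ and $E^-$ are $\Delta_i$ and
$\Delta_i^\vee$.

Apply the Gram--Schmidt process, level by level, to a reduced basis of $E^+$
listed by decreasing $p_b$. By HR we obtain a basis, with coordinates
convergent Laurent series in $\tau^{1/2}$, which is orthonormal for the
polarization at each small $\tau>0$. Let $\Lambda_i$ be its $R'$-span. It is
self-dual for $\beta$.

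The matrices of $x_j,y_j$ in this basis stay bounded as $\tau\to0$. This
follows from Lemma \ref{pol}(ii), by comparison with a fixed product on the
fibers of $\Delta_i$. The matrices of $w$ and $e_k$ are bounded too. So
$\Lambda_i$ is $\A$-stable. It contains $\lambda$, hence $\Delta_i$. The
module $M_i=\Lambda_i/\tau^{1/2}\Lambda_i$ is polarized, so it is
semisimple. Therefore
\begin{equation}\label{small}
\m\Lambda_i\subset\tau^{1/2}\Lambda_i.
\end{equation}
Also $L_i$ is a summand of $M_i$. So we may fix a polarization of each
$L_i$, with the lowest level in degree $p=0$.

\subsubsection{Admissible filtrations}

Call an $\A$-module of finite length {\it admissible} if it has two finite
decreasing filtrations $F,\bar F$ by $\sS$-submodules with
$$
xF^p\subset F^p,\quad yF^p\subset F^{p-1},\quad
y\bar F^q\subset\bar F^q,\quad x\bar F^q\subset\bar F^{q-1},
$$
such that $\gr_F$ is $\theta$-semistable and $\gr_{\bar F}$ is
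$(-\theta)$-semistable. The $L_i$ are admissible. By (\ref{theta}),
$\theta$ has trace zero on every $\A$-module of finite length. Hence
subquotients of admissible modules, with the induced filtrations, are
admissible.

Two finite filtrations of a finite dimensional space are always split by a
bigrading. The pairs $(p,q)$ that occur are the {\it types}, and the numbers
$p+q$ are the {\it weights}. The sum of the weights, with multiplicities, is
the {\it degree}. The degree is additive in exact sequences with induced
filtrations. All weights are $\ge m$ if and only if the subspaces
$F^p\cap\bar F^{m-p}$ span. So lower bounds on weights add under tensor
products, and are inherited under surjections preserving both filtrations.
A space is {\it pure} if all its weights are equal. Each $L_i$ is pure of
weight $0$.

\begin{lemma}\label{ss}
A semisimple admissible module $M$ is isomorphic, with both filtrations, to
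$\bigoplus L_i\otimes U_i$, where $U_i=\Hom_\A(L_i,M)$.
\end{lemma}

\begin{proof}
Let $F^kU_i$ consist of the maps sending each $F^p$ to $F^{p+k}$. Then
$\gr_FU_i$ embeds in $\Hom(\gr_FL_i,\gr_FM)$. The $\gr_FL_i$ are simple
objects of the semistable category. They are pairwise non-isomorphic, as
their lowest levels differ. So the evaluation map is injective on $\gr_F$,
hence bijective. The same holds for $\bar F$.
\end{proof}

\begin{lemma}\label{ext}
Let $M$ be an admissible module killed by $\tau$, with a simple submodule
$L''$ of weight $m''$ and simple quotient $L'=M/L''$ of weight $m'$. If
$m''\le m'-2$, then $M$ is semisimple.
\end{lemma}

\begin{proof}
We may assume $L'\not\cong L''$. Then $\mathbf C=\zeta$ on $M$, so
(\ref{theta}) holds. Grade $\Hom_\C(L',L'')$ by the shift in $p$. Say that a
family $(f_j,g_j)$ of $2n$ such maps has degree $k$ if the $f_j$ have degree
$k$ and the $g_j$ have degree $k-1$. The operator $dh=([x_j,h],[y_j,h])$ is
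the sum of
$$
d_0h=([\phi_j,h],-[\psi_j^*,h]),\qquad d_1h=([\psi_j,h],[\phi_j^*,h]),
$$
of degrees $0$ and $1$. By (\ref{mom}), $d_0^*d_1=0$.

An $\sS$-linear section $\sigma:L'\to M$ has a {\it defect}
$\omega=(f_j,g_j)=([x_j,\sigma],[y_j,\sigma])$. By (\ref{theta}),
$\sum([y_j,f_j]+[g_j,x_j])=0$, which says that $(d_0^*-d_1^*)\omega=0$.

Choose $\sigma$ preserving $F$, and another section $\bar\sigma$ preserving
$\bar F$. Then $\omega$ lies in degrees $\ge0$, and the defect $\bar\omega$
of $\bar\sigma$ lies in degrees $\le m''-m'+1\le-1$. For
$h=\sigma-\bar\sigma$ we have $dh=\omega-\bar\omega$. Taking the part of
degree $\ge0$ gives $\omega=dh_{\ge0}+d_1h_{-1}$. So $d_1h_{-1}$ is the
defect of the section $\sigma-h_{\ge0}$. Hence
$0=(d_0^*-d_1^*)d_1h_{-1}=-d_1^*d_1h_{-1}$, and this defect is zero.
\end{proof}

We now filter $V=V_i$. Since $E^+[\tau^{-1}]=E^-[\tau^{-1}]$, we can set
\begin{align*}
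F^pV&=\{v\in E^\pm[\tau^{-1}]:v=O(t^{-p})\text{ as }t\to\infty\},\\
\bar F^qV&=\{v\in V:\beta(F^pV,v)\subset\tau^{-p-q}\C[\tau^{-1}]
\text{ for all }p\}.
\end{align*}
Multiplication by $\tau$ shifts both filtrations by $-1$, and
$$
F^pV\cap\Delta_i=F^pE^+,\qquad F^pV\cap\Delta_i^\vee=F^pE^-.
$$

Call a $K$-basis $\{b\}$ of $V$, with integers $p_b$, {\it $F$-adapted} if
the $\tau^mb$ with $m\le p_b-p$ span $F^pV$ over $\C$ for all $p$; likewise
for $\bar F$. Reduced bases of $E^\pm$ are $F$-adapted. A basis is
$F$-adapted with degrees $p_b$ if and only if its dual basis is
$\bar F$-adapted with degrees $-p_b$. In particular $(\bar\Delta_i,F)$ is
the Hermitian dual of $(\overline{\Delta_i^\vee},\bar F)$, and the same
holds with $F,\bar F$ interchanged.

Let $F^p\A_K$ and $\bar F^q\A_K$ consist of the operators which shift the
corresponding filtrations of all $V_i$ by $p$ and $q$. These filtrations
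are multiplicative.

\begin{lemma}\label{adm}
If $T'\subset T$ are $\A$-stable lattices in $V_i$ or in $\A_K$, then
$T/T'$, with the induced filtrations, is admissible.
\end{lemma}

\begin{proof}
We have $\gr_F\bar\Delta_i=G^{r+\epsilon}$. By HR and Lemma \ref{pol}(iii),
it is semistable for the element $\theta$ at each small $\tau>0$. By
continuity it is semistable at $\tau=0$. Hence so are
$\gr_F(\tau^{-m}\Delta_i/\tau^m\Delta_i)$ and $\gr_F(T/T')$. For $\bar F$,
use duality and the lattice $\Delta_i^\vee$. Finally, evaluation on an
adapted basis identifies $\End V_i$, with either filtration, with a direct
sum of shifts of $V_i$.
\end{proof}

\subsubsection{Purity}

Put $J_0=\A$, $J_1=\m$ and $J_j=\m J_{j-1}+\tau J_{j-2}$. Let $T$ be $\A$ or
$\Delta_i$, and let $\tilde T$ be $\prod\End_{R'}\Lambda_i$ or $\Lambda_i$
respectively. Filter $T$ and its quotients by the $J_jT$, and write $\gr^j$
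for the graded pieces. On $\bar T$ this is the radical filtration.

\begin{proposition}\label{pure}
For all $j$ and $m$, the spaces $\gr^jT$ and $\gr^j(T/\tau^mT)$ are pure of
weight $-j$. If $\{v\}$, with $v\in J_{j_v}T$, lifts a basis of $\bar T$
adapted to the radical filtration, then the $\tau^{-j_v/2}v$ form a basis of
$\tilde T$.
\end{proposition}

\begin{proof}
We first show that $\gr^jT$ has weights $\ge-j$. By Lemma \ref{ss},
$\gr^0\Delta_i$ is $L_i$ with its chosen filtrations, since its lowest level
has type $(0,0)$. Next, $\gr^0\A=\bigoplus L_i\otimes U_i$, and
$1\in F^0\cap\bar F^0$. The $i$-th component of $1$ is $\sum b\otimes b^*$,
where $b$ runs over a homogeneous basis of $L_i$ and $b^*$ over a basis of
$U_i$. So $b^*\in F^{-p}\cap\bar F^p$ for $b\in L_i^p$, and $\gr^0\A$ has
weights $\ge0$.

Suppose that $\gr^1\A$ has a simple summand $L''$ of weight $\le-2$. Divide
$\A/J_2$ by the other summands of $\gr^1\A$. The result is an extension of
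$\gr^0\A$ by $L''$, with radical $L''$. But by Lemma \ref{ext} it splits
over every simple summand of $\gr^0\A$, a contradiction. So $\gr^1\A$ has
weights $\ge-1$. The claim now follows by induction from
$\gr^jT=\gr^1\A\cdot\gr^{j-1}T+\tau\gr^{j-2}T$. In particular,
\begin{equation}\label{low}
\deg\bar T\ge-\sum j_v.
\end{equation}

Now we compute this degree. Put $\deg_FT=\sum p\dim\gr_F^p\bar T$, and
likewise for $\bar F$. For lattices $T''\subset T'$, filtering $T'/\tau T''$
in two ways gives
$$
\deg_FT''=\deg_FT'-\dim T'/T'',
$$
and the same holds for $\bar F$. Adapted bases show that
$\deg_F\Delta_i+\deg_{\bar F}\Delta_i^\vee=0$. So
$\deg\bar\Delta_i=-\dim\Delta_i^\vee/\Delta_i$. They also show that
$\deg_F\End_R\Delta_i=\deg_{\bar F}\End_R\Delta_i^\vee=0$. All maximal
orders of a matrix algebra have the same covolume, so
$\deg\bar\A=-2\dim(\prod\End_R\Delta_i)/\A$. Since $\Lambda_i$ is self-dual
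and $R'$ has rank $2$ over $R$, in both cases
$$
\deg\bar T=-\dim_\C\tilde T/R'T.
$$

By (\ref{small}), $J_jT\subset\tau^{j/2}\tilde T$. Hence
$\dim\tilde T/R'T\ge\sum j_v$. Together with (\ref{low}) this forces
equality, so the $\tau^{-j_v/2}v$ form a basis of $\tilde T$. It follows
that the $\tau^kv$ with $k\ge0$ and $2k+j_v=j$ form a basis of $\gr^jT$. The
degree of $T/\tau^mT$ is $-\sum_v\sum_{k<m}(j_v+2k)$. This is the smallest
value allowed by the lower bounds on the weights of its graded pieces, so
these pieces are pure. For large $m$ they include $\gr^jT$.
\end{proof}

\subsubsection{Proof of Proposition \ref{HR}}\label{ss-cross}

By Proposition \ref{pure}, $\gr\Delta_i$ is a free bigraded
$\C[\tau]$-module, and $\gr\Delta_i/\tau\gr\Delta_i=\gr\bar\Delta_i$ as
bigraded spaces. Choose a homogeneous basis $\{b\}$, of types $(p_b,q_b)$,
and put $j_b=-p_b-q_b$. The vectors $\tau^{-j_b/2}b$ give a basis of $M_i$.
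Each $b$ lifts to $F^{p_b}E^+$. So those with $p_b\ge p$ lie in $F^pM_i$,
and they span it by a dimension count.

The pairing of $b$ and $b'$ in $M_i$ is the coefficient of $\tau^m$,
$2m=j_b+j_{b'}$, in $\beta$ of any lifts. Taking lifts in $F^{p_b}$ and
$\bar F^{q_{b'}}$, we see that it vanishes unless $m\le-p_b-q_{b'}$. By
symmetry, it vanishes unless $m\le-p_{b'}-q_b$. So it vanishes unless
$p_b-q_b=p_{b'}-q_{b'}$.

Since $M_i$ is polarized, we can orthogonalize this basis in the order of
decreasing $p_b$. This only subtracts from $b$ multiples of elements
$\tau^{p_{b'}-p_b}b'\in\gr\Delta_i$ of the same type as $b$. So we may
assume that any lifts $\hat b\in J_{j_b}\Delta_i$ satisfy
\begin{equation}\label{gram}
\beta(\hat b,\hat b')=\tau^{(j_b+j_{b'})/2}
\big((-1)^{p_b}\delta_{bb'}+O(\tau^{1/2})\big).
\end{equation}

Choose the lifts in $\bar F^{q_b}$. They form an $R$-basis of $\Delta_i$
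whose image in $\bar\Delta_i$ is adapted to $\bar F$. This basis is
$\bar F$-adapted: from an element of $\bar F^qV_i$ we can subtract leading
terms until it lies in $\bar F^qV_i\cap\tau^m\Delta_i$, which is zero for
large $m$. The dual basis is then an $F$-adapted $R$-basis of
$\Delta_i^\vee$, hence a reduced basis of $E^-$, with degrees $-q_b$.

The Gram matrix of the dual basis is rational in $t$ and is inverse to
(\ref{gram}). Rescale its vectors by $|\tau|^{j_b/2}$. As $\tau\to0$ through
negative values, the matrix tends to the diagonal matrix with entries
$(-1)^{p_b+j_b}=(-1)^{q_b}$. This is HR just to the left of $r$. \qed

\subsubsection{End of the proof of Theorem \ref{main}}

The results above now hold at every real $r$. By Lemma \ref{ss} and
Proposition \ref{pure},
$$
\gr^j\bar\Delta_i=\bigoplus_{i'}L_{i'}\otimes U^j_{ii'},
\qquad U^j_{ii'}\text{ pure of weight }-j.
$$
Let $Y$ be the matrix of characters of the $\gr_FL_{(\mu,0)}$, defined like
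$X^r$. Since $L_{(\mu,k)}$ has the quotient filtration from
$\bar\Delta_{(\mu,k)}$, its character is $z^k$ times that of $L_{(\mu,0)}$,
modulo $z^{N+1}$.

The fiber of $E^+$ at $r$ is $(\bar\Delta_i,F)$, and the fiber of $E^-$ is
the Hermitian dual of $(\bar\Delta_i,\bar F)$. Hence
$$
X^{r+\epsilon}=P^+_rY,\qquad X^{r-\epsilon}=P^-_rY,
$$
where each basis vector of type $(p,q)$ in $U^j_{(\lambda,0)(\mu,k)}$
contributes $u^pz^k$ to $(P_r^+)_{\lambda\mu}$ and $u^{-q}z^k$ to
$(P_r^-)_{\lambda\mu}$. Here $\kappa_\lambda-\kappa_\mu=rk$, so
$P_r^\pm\in\mathcal G_r$ modulo $z^{N+1}$. By (\ref{ends}), $\Omega$ is the
ordered product of the matrices $P_r^-(P_r^+)^{-1}$. Uniqueness in
(\ref{fact}) gives
\begin{equation}\label{wall}
B_rP_r^+=P_r^-\pmod{z^{N+1}}.
\end{equation}

Now take $r=1$. Split $\Irr W$ into classes $\Gamma$ according to
$\kappa_\lambda$ modulo $\Z$, so that $\cO_c=\bigoplus\cO_\Gamma$. For a
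class $\Gamma$, take $\zeta=-\max_{\lambda\in\Gamma}\kappa_\lambda$. The
indices are then $i=(\lambda,-\zeta-\kappa_\lambda)$, one for each
$\lambda\in\Gamma$. By the choice of $N$, the $U^j_{ii'}$ for these indices
determine the full rows of $P_1^\pm$.

Give level $k$ to the generalized $(\zeta+k)$-eigenspace of $\mathbf h$ on a
module in $\cO_\Gamma$. Truncation is an equivalence from $\cO_\Gamma$ to
finite dimensional $\bar\A$-modules. Indeed, by the PBW theorem
$\bar\A^{\rm op}$ is the endomorphism algebra of the projective generator
representing $M\mapsto M_0\oplus\dots\oplus M_N$, see
\cite[Section 2.4]{GGOR}. In particular, $P_1^+$ at $u=z=1$ is the
decomposition matrix of $\cO_c$.

The center $Z(\A)$ is a direct summand of the $R$-module $\A$, of rank
$|\Gamma|$. So $Z(\A)/\tau Z(\A)$ embeds in $Z(\bar\A)$. By Theorem
\ref{center} below, the dimensions of the $Z(\bar\A)$ add up to at most
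$|\Irr W|$. Hence $Z(\A)\to Z(\bar\A)$ is surjective.

It follows that every $R$-linear derivation of $\A$ is inner. Indeed, it
has the form $[\gamma,\cdot]$ with $\gamma\in\A_K$. If $\tau^m\gamma\in\A$
with $m>0$, then $\tau^m\gamma$ is central modulo $\tau$. Subtracting a
central element from $\gamma$, we can therefore lower $m$.

By Proposition \ref{pure}, $\A/\tau^m\A$ and $\Delta_i/\tau^m\Delta_i$ are
complex mixed Hodge structures. Such structures have a functorial bigrading
which is compatible with tensor products and induces the Hodge decomposition
on the graded pieces \cite[1.2.11]{De}. Let $\partial$ act by $p-q$ on the
component of type $(p,q)$. Since $\tau$ has type $(-1,-1)$, in the limit
$\partial$ is an $R$-linear derivation of $\A$, and it acts compatibly on
each $\Delta_i$.

Write $\partial=[\gamma,\cdot]$ on $\A$, with $\gamma\in\A$. On $\Delta_i$
the operator $\partial-\gamma$ commutes with $\A$, so it is a scalar. Let
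$\ell_i$ be its value at $\tau=0$. Then $(p-q)-\gamma$ acts by $\ell_i$ on
every $\gr^j\bar\Delta_i$, and in particular on $L_i$. Hence $p-q$ acts on
$U^j_{ii'}$ by $\ell:=\ell_i-\ell_{i'}$. Since $p+q=-j$, at $z=1$ we obtain
\begin{equation}\label{tate}
(P_1^\pm)_{\lambda\mu}=\sum_j\dim U^j_{ii'}\;u^{(\ell\mp j)/2},
\end{equation}
where $i,i'$ correspond to $\lambda,\mu$.

For $\lambda\ne\mu$, only $j\ge1$ occurs. So $(P_1^+)_{\lambda\mu}$ and
$(P_1^-)_{\lambda\mu}$ have nonnegative coefficients and no monomial in
common. By (\ref{wall}),
$$
(P_1^-)_{\lambda\mu}-(P_1^+)_{\lambda\mu}
=\sum_{\nu\ne\lambda}B_{\lambda\nu}(P_1^+)_{\nu\mu}.
$$
Thus $P_1^+|_{z=1}$ satisfies (\ref{rec}), and so equals $P$. \qed

\begin{remark}
By (\ref{tate}), the matrices $P$ and $BP$ also give the composition factors
of each radical layer of $\Delta_c(\lambda)$. Orthogonalizing (\ref{gram})
in the order of increasing $j_b$ shows that the radical filtration is the
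Jantzen filtration for the deformation in $t$.
\end{remark}

\section{The main theorem -- the case of complex parameters}

The space of parameters has a rational structure on which the
$\kappa_\lambda$ are rational linear functions \cite[Section 2]{L1}. Its
real points are the real parameters. For an arbitrary $c$, let $\mathcal F$
be the intersection of all hyperplanes $\kappa_\lambda-\kappa_\mu=m$,
$m\in\mathbb Q$, which contain $c$. Choose a real $c'\in\mathcal F$ lying on
exactly the same such hyperplanes as $c$. This is possible because there are
only countably many to avoid.

\begin{theorem}
Theorem \ref{main} and Corollary \ref{supp} hold for $c$, with the matrix
$P$ computed for $c'$.
\end{theorem}

\begin{proof}
We use the following consequence of \cite[Proposition 4.2]{L1}. There is a
lattice of full rank in the space of rational parameters with this property:
if two parameters differ by an element of the lattice, and give the same set
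of pairs with $\kappa_\lambda-\kappa_\mu\in\mathbb Q_{>0}$, then their
categories $\cO$ are related by an equivalence preserving the standard
modules and their labels. (Compare both with a third parameter in an
adjacent open chamber.)

This applies to the translates of $c$ by lattice vectors parallel to
$\mathcal F$. At all of them, $L(\lambda)$ therefore has the same graded
$W$-character, with $\lambda$ in degree $0$. These translates are Zariski
dense in $\mathcal F$. The character records the ranks of the contravariant
pairing on the isotypic components, and this pairing is polynomial in the
parameter. So the character is the generic one on $\mathcal F$. The same
argument applies to $c'$. Hence $c$ and $c'$ have the same irreducible
characters, and the same decomposition matrix.
\end{proof}

\section{The center of category $\cO$}

Let $Z(\cO_c)$ be the algebra of endomorphisms of the identity functor.

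\begin{theorem}\label{center}
For every $W$ and $c$, one has $\dim Z(\cO_c)\le|\Irr W|$.
\end{theorem}

By \cite{GGOR}, $Z(\cO_c)$ is the center of the Hecke algebra. So the
theorem is known for Coxeter groups \cite{GR} and for $G(\ell,1,n)$
\cite{HS}. The connection used below goes back to Opdam \cite{O}. The use of
flags of eigenspaces is suggested by the work of He and Nie \cite{HN}.

\subsection{A lemma on Hermitian forms}

Let $U\neq0$ be a finite dimensional Hermitian space, $U^\circ$ the
complement of finitely many proper complex subspaces, and $\{Q_\nu\}$ a
finite family of Hermitian forms on $U$. A {\it selection} assigns to each
$p\in U^\circ$ a set $A(p)$ of indices, subject to the following condition:
locally on $U^\circ$, $A(p)$ is the set of maximizers of $Q_\nu(p)$ within a
fixed nonempty set of indices.

A selection is constant on every connected subset of $U^\circ$ on which the
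signs of all $Q_\nu-Q_{\nu'}$ are constant. A semialgebraic set has finitely
many components, so there are only finitely many selections.

Let $E_1,\dots,E_m$ be the eigenspaces of $Q_\nu$, in decreasing order of
the eigenvalues. Call $\nu$ {\it leading} for $A$ if
$$
\nu\in A\big(v_1+\epsilon_1(v_2+\epsilon_2(v_3+\cdots))\big)
$$
whenever each $v_k\in E_k$ avoids a certain finite union of proper
subspaces, and $\epsilon_{m-1},\dots,\epsilon_1>0$, chosen in this order,
are sufficiently small.

\begin{lemma}\label{sel}
Every selection has a leading index.
\end{lemma}

\begin{proof}
Let $g(p)=Q_\nu(p)$ for $\nu\in A(p)$. This function is homogeneous of
degree $2$. For large $C$, the function $g+C|\cdot|^2$ is locally a maximum
of convex quadratic forms. Generic segments lie in $U^\circ$, so it extends
to a convex function on $U$. We prove by induction on $\dim U$ that there is
a leading $\nu$ such that the largest eigenvalue of $Q_\nu$ is
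$\max_{|p|=1}g(p)$. Subtracting a multiple of $|\cdot|^2$ from all the
forms, we may assume that this maximum is $0$.

Suppose that $g(p)=0$, and that $\nu$ occurs in $A$ arbitrarily close to
$p$. Passing to the limit in the subgradient inequality gives
$0\ge g(p+v)\ge dQ_\nu(p)v-C|v|^2$ for all $v$. So $p\in\ker Q_\nu$.

Stratify $U$ by the removed subspaces and all the $\ker Q_\nu$. Choose a
stratum $E^\circ$ of maximal dimension among those containing a zero of $g$.
It is connected, and is open in a subspace $E\ne0$. Near a zero
$p\in E^\circ$, all indices occurring in $A$ satisfy
$E\subset\ker Q_\nu$. If $E=U$, then $A$ is constant on $E^\circ$ and any of
its members is leading.

Otherwise, near $p$ the selection is constant along $E$ and under rescaling
of the $E^\perp$-component. So $A(e+v)=A'(v)$ for $e\in E$ near $p$ and
small $v\in E^\perp$. Here $A'$ is a selection on $E^\perp$, for the removed
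subspaces which contain $E$. Also $g(e+v)=g'(v)$, where $g'$ is attached to
$A'$. Hence the zeros of $g$ are open and closed in $E^\circ$. So $g=0$ on
$E^\circ$, and $A'$ does not depend on $p\in E^\circ$.

By the maximality of $E^\circ$, we have $g'<0$ on $E^\perp\setminus0$. The
leading index $\nu$ for $A'$ given by induction therefore has $Q_\nu$
negative definite on $E^\perp$ and zero on $E$. So $E_1=E$, and $\nu$ is
leading for $A$.
\end{proof}

\subsection{The Dunkl connection}

Let $f\in Z(\cO_c)$. The modules $H/H\h^m$ generate $\cO_c$, and right
multiplication by $x$, $y$ or $w$ gives morphisms between them. So $f$ gives
a bimodule endomorphism of $\varprojlim H/H\h^m$, and is determined by it.
Write the elements of this bimodule as $\sum P(x)\,w\,Q(y)$. Then $f$ is
given by a matrix $F=\sum F_k$, where $F_k$ is an $\End(\C W)$-valued
polynomial in $(\xi,\eta)\in\h\times\h^*$. Since $f$ commutes with
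$[\mathbf h,\cdot]$, we may take $F_k$ of bidegree $(k,k)$.

Let $\Theta$ be the diagonal matrix with entries $\Theta_w=\eta(w^{-1}\xi)$.
Let $l_s,r_s$ be left and right multiplication by $s$ on $\C W$. The
commutation relations give constants $c'_s,c''_s$ such that the components
of the connection
$$
\nabla=d+d\Theta-\omega,\qquad
\omega=\sum_s\big(c_s'\,l_s\,d\log\alpha_s(\xi)
+c_s''\,r_s\,d\log\eta(\alpha_s^\vee)\big),
$$
are left multiplication by $y-\sum c_s'\alpha_s(y)\alpha_s^{-1}s$ and the
analogous right multiplication attached to $x$. These operators commute, by
the commutativity of Dunkl operators. So $\nabla$ is flat on
$U^\circ=\h_{\rm reg}\times\h^*_{\rm reg}$, and $F$ commutes with $\nabla$.
Also $F$ is equivariant under $W\times W$.

Contracting with the Euler field in $\xi$ gives
$$
kF_k-\Big[\sum c'_sl_s,F_k\Big]=-[\Theta,F_{k-1}].
$$
So $\|F_k\|\le Ck^{-1}|\xi||\eta|\,\|F_{k-1}\|$ for large $k$, and $F$ is
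entire.

\begin{lemma}\label{asy}
Every point of $U^\circ$ has a neighborhood $\mathcal N$ such that, on the
points $\rho p$ with $p\in\mathcal N$ and $\rho\gg0$, the connection
$\nabla$ has a fundamental matrix $\Psi=(1+o(1))e^{-\Theta}$ as
$\rho\to\infty$.
\end{lemma}

\begin{proof}
Choose $v\in\h$ and a small ball $\mathcal N$ so that for
$(\xi,\eta)\in\mathcal N$ the ratios $\alpha_s(v)/\alpha_s(\xi)$ are not
real, and the real parts of the numbers $D_w=\eta(w^{-1}v)$ differ by at
least $3\delta>0$. Fix $w$. Along the line
$\sigma\mapsto\rho(\xi+\sigma v,\eta)$, $\sigma\in\mathbb R$, a flat section
multiplied by $e^{\rho^2D_w\sigma}$ satisfies
$$
\chi'+\rho^2(D-D_w)\chi=C(\sigma)\chi,
$$
where $D={\rm diag}(D_{w'})$ and $C$ is uniformly bounded.

Use the norm $\sup e^{-\delta\rho^2|\sigma|}|\chi(\sigma)|$. The operator on
the left has kernel $\C w$, and a right inverse of norm $O(\rho^{-2})$. So
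for large $\rho$ the solutions of finite norm form a line, and their values
at $\sigma=0$ are proportional to $w+O(\rho^{-2})$. The same holds with
$2\delta$ in place of $\delta$, and gives the same line. Parallel transport
to a nearby value of $(\rho,\xi,\eta)$, at fixed $\sigma$, has norm
$O(e^{\epsilon|\sigma|})$ with $\epsilon$ small. So these lines form a flat
subbundle.

Write a nonzero flat section of it as $h\cdot(w+O(\rho^{-2}))$, where the
error term has no $w$-component. Since $\omega$ has zero diagonal,
$$
d\log(he^{\Theta_w})=O(\rho^{-2})(|d\rho|/\rho+|dp|).
$$
Hence $he^{\Theta_w}$ tends to a nonzero constant, independent of $p$.
\end{proof}

\subsection{Proof of Theorem \ref{center}}

For $\nu=(w,w')\in W\times W$, put $Q_\nu={\rm Re}(\Theta_{w'}-\Theta_w)$.
This is a Hermitian form on $U=\h\oplus\overline{\h^*}$. The group
$W\times W$ acts unitarily on $U$, preserves $U^\circ$, and permutes the
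indices $\nu$ by simultaneous left and right multiplication. The orbits of
indices correspond to the conjugacy classes of $w'w^{-1}$.

In the setting of Lemma \ref{asy} we have $F=\Psi N\Psi^{-1}$, where $N$ is
a constant matrix depending linearly on $f$. Thus
$$
F(\rho p)=(1+o(1))
\big(N_{ww'}e^{\rho^2(\Theta_{w'}-\Theta_w)(p)}\big)(1+o(1)).
$$
Let $f\ne0$, so that $N\ne0$. Let $A(p)$ be the set of maximizers of
$Q_\nu(p)$ among the $\nu$ with $N_\nu\ne0$. By the last formula, $A(p)$
consists of those $\nu$ for which $|F_\nu(\rho p)|/\|F(\rho p)\|$ does not
tend to zero. So $A(p)$ does not depend on $\Psi$, and $A$ is a
$W\times W$-equivariant selection.

Choose one index $\nu$ in each orbit. There are finitely many selections,
so we can fix a point $p_\nu\in U^\circ$ such that $\nu\in A(p_\nu)$ for
every selection $A$ for which $\nu$ is leading. Fix $\Psi$ near $p_\nu$.
Then $f\mapsto N_\nu$ is a linear functional on $Z(\cO_c)$.

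If $f\ne0$, then by Lemma \ref{sel} and equivariance one of the chosen
indices is leading for the selection of $f$. The corresponding functional
does not vanish on $f$. So these $|\Irr W|$ functionals have zero common
kernel. \qed

\end{document}
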